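\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{claim}[theo]{Claim}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\dlog}{{\rm dlog}\,}
\begin{document}
\title{Kimura's relation holds for $0$-cycles\\ on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
Let $S$ be a smooth complex projective surface with $q=0$. Chow groups will have rational coefficients. By Mumford's theorem \cite{mumford}, a self-correspondence of $S$ which annihilates $CH_0(S)_{hom}$ annihilates $H^{2,0}(S)$, and Bloch's conjecture predicts the converse. The case $p_g=0$ is treated in the recent preprint \cite{openai}. For $K3$ surfaces, the known cases mostly come from symmetries: symplectic involutions \cite{voisininv}, symplectic automorphisms of finite order \cite{huyaut}, and more general automorphisms and autoequivalences \cite{lyz}, \cite{chenli}.

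A very general $K3$ surface has few symmetries, but its powers carry an action of the symmetric group, and this action is the subject of two central conjectures. For cycles $\gamma_1,\ldots,\gamma_N$ on a variety $X$, put
$$\gamma_1\wedge\ldots\wedge\gamma_N:=\sum_{\sigma\in\mathfrak{S}_N}{\rm sgn}(\sigma)\,\gamma_{\sigma(1)}\times\ldots\times\gamma_{\sigma(N)}\in CH_*(X^N).$$
Let $A_N=\frac{1}{N!}\sum_\sigma{\rm sgn}(\sigma)\,{\rm Graph}(\sigma)\in CH^{2N}(S^N\times S^N)$ be the antisymmetrizer.

\begin{conj}[Kimura \cite{kimura}, O'Sullivan]\label{conjk}
$A_N=0$ for $N$ large.
\end{conj}
By Kimura's nilpotence theorem, this relation would imply that every self-correspondence of $S$ annihilating $H^{2,0}(S)$ is nilpotent on $CH_0(S)_{hom}$. For $0$-cycles there is a more precise prediction, which is an instance of the generalized Bloch conjecture.

\begin{conj}[Voisin \cite{voisinself}]\label{conjv}
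If $N>p_g(S)$, then $a_1\wedge\ldots\wedge a_N=0$ for all $a_i\in CH_0(S)_{hom}$. For a $K3$ surface, this says that $a\times b=b\times a$ for $a,\,b\in CH_0(S)_{hom}$.
\end{conj}

Among $K3$ surfaces, Conjecture \ref{conjk} is known for Kummer surfaces, for Picard number at least $19$ \cite{pedrini}, and for several special families, see for instance \cite{bola}, \cite{flofu}, \cite{gu}. Conjecture \ref{conjv} is known for Kummer surfaces, for a ten-dimensional family of double planes \cite{voisinself}, and in further special cases \cite{laterveer}. To our knowledge, for a very general polarized $K3$ surface, the literature does not establish the vanishing of $a_1\wedge\ldots\wedge a_N$ for any value of $N$.

We prove Kimura's relation on $0$-cycles, and on cycles of any fixed dimension, for all projective $K3$ surfaces:

\begin{theo}\label{main}
Let $S$ be a complex projective $K3$ surface. There is an integer $N_0$ with the following properties.

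(i) For $N\geq N_0$ and all points $x_1,\ldots,x_N$ of $S$,
$$\sum_{\sigma\in\mathfrak{S}_N}{\rm sgn}(\sigma)\,(x_{\sigma(1)},\ldots,x_{\sigma(N)})=0\ \ {\rm in}\ CH_0(S^N).$$
This holds with integral coefficients as well.

(ii) For every $N$, the class $A_N$ is supported on $W\times S^N$, where $W\subset S^N$ is closed of codimension $\lfloor N/N_0\rfloor$. In particular, $A_N$ annihilates $CH_k(S^N)$ and $CH^k(S^N)$ when $N\geq(k+1)N_0$.
\end{theo}

The method also gives Conjecture \ref{conjv} for all $K3$ surfaces, up to a factor which is detected by holomorphic forms:

\begin{theo}\label{stable}
Let $S$ be a complex projective $K3$ surface. There exist a smooth projective variety $B$ and a correspondence $\Xi\in CH^{\dim B}(B\times B)$, whose action on $H^0(B,K_B)$ is nonzero, such that
$$(a\times b-b\times a)\times\Xi_*(v)=0\ \ {\rm in}\ CH_0(S\times S\times B)$$
for all $a,\,b\in CH_0(S)_{hom}$ and all $v\in B$.
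\end{theo}
By Mumford's theorem, the cycles $a\times b\times\Xi_*(v)$ themselves are in general nonzero. For cubic fourfolds, where finite dimensionality is also open, we obtain a uniform bound:

\begin{theo}\label{cubic}
There is an integer $N_1$ such that, for every smooth complex cubic fourfold $X$, every $N\geq N_1$ and all $\gamma_i\in CH_1(X)$, one has $\gamma_1\wedge\ldots\wedge\gamma_N=0$ in $CH_N(X^N)$.
\end{theo}

These results fall short of the two conjectures. We do not know how to remove the factor $\Xi_*(v)$, and Conjecture \ref{conjk} would require codimension $>N$ in Theorem \ref{main}(ii), see Remark \ref{slope}.

In section \ref{secell}, we reduce the three theorems to a statement about an elliptic surface $Y$ in Legendre form, which is proved in section \ref{secproof}. There we write the points of $Y$ as $2\times2$ matrices with polynomial entries. Voisin's theorem on symplectic involutions, applied to Kummer surfaces, shows that the alternating cycle attached to $N$ points depends only on the product of the $N$ matrices and on a divisor of the base curve. These data are parameterized by a uniruled variety when $N>p_g(Y)$.

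Several ideas are borrowed. The refactorization of matrix polynomials is a classical source of Yang--Baxter maps \cite{veselov}, \cite{abs}, and our matrices are Hecke modifications of the kind used for rigid local systems in \cite{hny}. Passing to a model with a smaller canonical class and the same $0$-cycles goes back to Bloch, Kas and Lieberman \cite{bkl}; for $N=2$, the model was suggested by the Shioda--Inose construction \cite{si}. The last step, which follows a curve until it meets a divisor on which the cycle vanishes, is taken from \cite{voisininv}.

\section{Surfaces covered by elliptic curves\label{secell}}
We write $CH_0(Y)_{alb}$ for the kernel of the Albanese map on $CH_0(Y)_{hom}$. The following standard facts will be used freely.
\begin{itemize}
\item The product $\gamma_1\wedge\ldots\wedge\gamma_N$ is multilinear, alternating and compatible with correspondences. It vanishes as soon as the product of some subfamily vanishes.
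\item A correspondence from a connected smooth projective variety with $q=0$ to $Y$ sends $0$-cycles of degree $0$ into $CH_0(Y)_{alb}$.
\item $CH_0$ of a smooth projective variety is a birational invariant, and it is generated by the points lying outside any given countable union of proper closed subsets.
\end{itemize}

\begin{Defi}
Let $C$ be a smooth projective curve of genus $g$, and let $\lambda:C\rightarrow\mathbb{P}^1$ be a nonconstant function whose polar divisor has the form $2D$. Put $e=\deg D$. The associated Legendre surface is the relatively minimal elliptic surface $Y\rightarrow C$ with generic fiber
$$\eta^2=x(1-x)(x-\lambda).$$
A model surface is either a Legendre surface or the product $E\times C$ of an elliptic curve and a smooth projective curve.
\end{Defi}
The sections $1$ and $\lambda$ of $\mathcal{O}_C(2D)$ have no common zero, so they define a semistable Weierstrass model with fundamental line bundle $\mathcal{O}_C(D)$. Thus $K_Y$ is the pull-back of $K_C+D$, and $p_g(Y)=g+e-1$.

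Let $\iota$ be the involution $\eta\mapsto-\eta$ of $Y$, and put $\delta(y)=[y]-[\iota(y)]$. Section \ref{secproof} is devoted to the following result.

\begin{prop}\label{key}
Let $Y$ be a Legendre surface and let $N\geq g+e$. Then
$\delta(y_1)\wedge\ldots\wedge\delta(y_N)=0$ in $CH_0(Y^N)$ for all $y_1,\ldots,y_N\in Y$.
\end{prop}

\begin{lemm}\label{model}
(i) An irreducible projective surface which is swept out by a family of curves of geometric genus $\leq1$ is rationally dominated by a model surface.

(ii) If $Y$ is a model surface and $N>p_g(Y)$, then $a_1\wedge\ldots\wedge a_N=0$ for all $a_i\in CH_0(Y)_{alb}$.
\end{lemm}
{\bf Proof.} (i) The surface is dominated by a fibration in curves of genus $\leq1$, and after a base change we may assume that there is a section. If the genus is $0$ or the $j$-invariant is constant, a further base change makes the fibration birational to a product, which is dominated by some $E\times C$. Otherwise we make the $2$-torsion rational. The equation becomes $\eta^2=u\,x(1-x)(x-\lambda)$ with $\lambda$ nonconstant, and it remains to adjoin $\sqrt{u}$ and $\sqrt{\lambda}$.

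(ii) If $Y$ is a Legendre surface, then $Y/\iota$ is birationally ruled over $C$, so the $\iota$-invariant part of $CH_0(Y)$ injects into $CH_0(C)$. Hence $CH_0(Y)_{alb}$ is antiinvariant. Its elements are combinations of the $\delta(y)$, and Proposition \ref{key} applies.

If $Y=E\times C$, then $p_g(Y)=g$, and $CH_0(Y)_{alb}$ is spanned by the products $\alpha\times\beta$ of $0$-cycles of degree $0$. For $N>g$, the $\mathfrak{S}_N$-invariant part of $CH_0(C^N)$ is $CH_0(J(C))$, where a Pontryagin product of $N$ cycles of degree $0$ vanishes \cite{blochab}. Therefore $\sum_\sigma\beta_{\sigma(1)}\times\ldots\times\beta_{\sigma(N)}=0$. The same statement for $E$ and $N=2$ shows that $\alpha_1\times\ldots\times\alpha_N$ is alternating in the $\alpha_i$. The product of the $\alpha_i\times\beta_i$ is thus
$$(\alpha_1\times\ldots\times\alpha_N)\times\sum_\sigma\beta_{\sigma(1)}\times\ldots\times\beta_{\sigma(N)}=0.$$
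\cqfd

{\bf Proof of Theorem \ref{main}.} By the theorem of Bogomolov and Mumford \cite{mm}, \cite[Chapter 13]{huybook}, $S$ is swept out by curves of geometric genus one. So there is a dominant rational map $f:Y\dashrightarrow S$ from a model surface. Put $m=\deg f$ and $p=p_g(Y)$.

For $a\in CH_0(S)_{hom}$, we have $f^*a\in CH_0(Y)_{alb}$ and $f_*f^*a=ma$. By Lemma \ref{model}, the product of any $p+1$ elements of $CH_0(S)_{hom}$ vanishes. Fix $o\in S$ and write $x_i=o+a_i$. As $o\wedge o=0$, we obtain (i) with $N_0=p+2$. The integral Chow group of $0$-cycles of $S^N$ has no torsion \cite{roitman}, which gives the integral statement.

By (i) and the theorem of Bloch and Srinivas \cite{bs}, $A_{N_0}$ is supported on $W_0\times S^{N_0}$ for some divisor $W_0$. Put $r=\lfloor N/N_0\rfloor$. The identity
$$A_N=A_N\circ\bigl(A_{N_0}^{\times r}\times\Delta_{S^{N-rN_0}}\bigr)$$
shows that $A_N$ is supported on $W\times S^N$, with $W=W_0^r\times S^{N-rN_0}$. Hence it annihilates $CH_k$ for $k<r$. Being equal to its transpose, it is also supported on $S^N\times W$, so it annihilates $CH^k$ for $k<r$.
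\cqfd

\begin{rema}\label{slope}{\rm
Let $i:\widetilde{W}\rightarrow S^N$ be a desingularization of $W$. Then $A_N=A_N\circ{}^tA_N$ factors through $i^*i_*$, which is a correspondence of dimension $2\dim W-2N$. A support of codimension $>N$ would therefore give $A_N=0$.}
\end{rema}

{\bf Proof of Theorem \ref{stable}.} We keep the notation above. Murre \cite{murre} constructs a self-correspondence $\pi$ of $Y$ which acts as the identity on $H^{2,0}(Y)$, and on $CH_0(Y)$ as a projector onto $CH_0(Y)_{alb}$. Put
$$\rho=\Bigl(Id-\frac{1}{m}f^*f_*\Bigr)\circ\pi.$$
On $0$-cycles, $\rho$ is a projector with $f_*\rho=0$, and $\rho f^*a=0$ for $a\in CH_0(S)_{hom}$. On $H^{2,0}(Y)$ it has rank $\geq p-1$, since $f^*f_*$ factors through $H^{2,0}(S)$.

Take $B=Y^{p-1}$, and let $\Xi$ be $\rho^{\times(p-1)}$ followed by antisymmetrization, so that
$$\Xi_*(y_2,\ldots,y_p)=\rho(y_2)\wedge\ldots\wedge\rho(y_p).$$
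(If $p=1$, then $B$ is a point and $\Xi$ is the identity.) The action of $\Xi$ on $H^0(B,K_B)=H^{2,0}(Y)^{\otimes(p-1)}$ is nonzero because $\bigwedge^{p-1}\rho^*\neq0$. By Lemma \ref{model},
$$f^*a\wedge f^*b\wedge\rho(y_2)\wedge\ldots\wedge\rho(y_p)=0.$$
Apply $f_*\times f_*\times\rho^{\times(p-1)}$. The only terms which survive have $f^*a$ and $f^*b$ in the first two places, and their sum is $m^2(a\times b-b\times a)\times\Xi_*(y_2,\ldots,y_p)$.
\cqfd

\begin{rema}{\rm
Bloch's conjecture for projectors follows, up to a factor of the same kind. Suppose that $\Gamma\in CH^2(S\times S)$ is idempotent and annihilates $H^{2,0}(S)$. Write Theorem \ref{stable} for $\Gamma_*a$ and $b-\Gamma_*b$, and apply $\Gamma_*$ to the first factor. We get
$$\Gamma_*a\times(b-\Gamma_*b)\times\Xi_*(v)=0,$$
and the correspondence $(\Delta_S-\Gamma)\times\Xi$ is nonzero on $H^0(K_{S\times B})$.}
\end{rema}

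We turn to cubic fourfolds. For $x\in X$, let $C_x$ be the scheme of lines of $X$ through $x$.

\begin{lemm}\label{curve}
A general cubic fourfold $X$ contains an irreducible curve $\Gamma$ such that $C_x$ is an integral curve of geometric genus $\leq1$ for general $x\in\Gamma$.
\end{lemm}
{\bf Proof.} Let $I$ be the variety of tuples $(f,H,p_0,\ldots,p_3)$, where $f$ is a cubic form, $H\subset\mathbb{P}^5$ is a hyperplane, and the $p_i\in H$ are linearly independent singular points of $f_{\mid H}$. It is a vector bundle of rank $56-20$ over a $GL_6$-homogeneous variety of dimension $21$, so it is irreducible of dimension $57$.

Take $H=\{x_5=0\}$ and let the $p_i$ be the first four coordinate points. For general $f$ in the corresponding fiber, the $p_i$ are ordinary nodes of $f_{\mid H}$, and $\partial_5f(p_i)\neq0$. For fixed $i\leq 3$, the forms $x_i\partial_jf$ with $j\leq4$ give all the $1$-jets on $H$ which vanish at $p_i$, and have zero $1$-jet at the other three points. The form $x_i\partial_5f$ is nonzero at $p_i$ and vanishes at the other three points. So the tangent space to the $GL_6$-orbit of $f$ surjects onto the $20$-dimensional space of jets. It follows that $I$ dominates the $56$-dimensional space of cubic forms, with general fiber a curve.

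The point $p_0$ determines $H=T_{p_0}X$, and $X\cap H$ has finitely many singular points. Thus $p_0$ traces out a curve $\Gamma\subset X$ along any component of this fiber.

Finally, write $f_{\mid H}=x_0f_2+f_3$, with $f_2,\,f_3$ in the variables $x_1,\ldots,x_4$. Then $C_{p_0}=\{f_2=f_3=0\}\subset\mathbb{P}^3$. At a general point of $I$, $f_3$ is a general cubic singular at three given points, and $f_2$ is a general quadric through these points. By Bertini's theorem $C_{p_0}$ is integral. It has arithmetic genus $4$ and at least three singular points.
\cqfd

{\bf Proof of Theorem \ref{cubic}.} The variety of lines $F$ of $X$ is a smooth connected fourfold with $q=0$ \cite{bd}, and $CH_1(X)$ is generated by lines \cite{shen}.

Suppose first that $X$ is general. Then no hyperplane section of $X$ is a cone, so all the $C_x$ are curves \cite{cs}, and the universal line is flat over $X$. Its restriction over the curve $\Gamma$ of Lemma \ref{curve} is therefore an irreducible surface. By Lemma \ref{model}, the set $\Sigma\subset F$ of lines meeting $\Gamma$ is the image of a smooth projective surface $Y$ birational to a model surface.

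We need a case of Shen's secant relation \cite{shen}, which we check directly since $\Gamma$ may be singular. Let $d=\deg\Gamma$, let $\widetilde\Gamma$ be the normalization, and let $h$ be the hyperplane class of $X$. The pairs of incident lines in $\Sigma\times F$ form a variety of dimension $\leq4$. So a general line $\ell\subset X$ is disjoint from $\Gamma$ and meets only finitely many lines of $\Sigma$.

Consider the $\mathbb{P}^1$-bundle $Q\rightarrow\widetilde\Gamma\times\ell$ whose fiber over $(x,y)$ is the line $\{ux+vy\}$, with its map $\psi:Q\rightarrow\mathbb{P}^5$. Let $h_1,\,h_2$ be the hyperplane classes of $\widetilde\Gamma$ and $\ell$. The equation of $X$ pulls back to $uv(u\alpha+v\beta)$, where $\alpha$ and $\beta$ are sections of $2h_1+h_2$ and $h_1+2h_2$. The scheme $\{\alpha=\beta=0\}\subset\widetilde\Gamma\times\ell$ is finite, and defines a $0$-cycle $\theta(\ell)$ on $\Sigma$.

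On the surface $R=\{u\alpha+v\beta=0\}$, the expression $\beta/u=-\alpha/v$ is a regular section of $2h_1+2h_2-\psi^*h$. The image of its divisor in $X$ is the sum of the lines in $\theta(\ell)$. Now we compute in $CH_1(X)/\mathbb{Q}h^3$. Intersecting $X$ with a plane $\langle x,\ell\rangle$, and with a cone over $\Gamma$ with vertex on $\ell$, gives
$$\psi_*(h_1\cdot R)=-d\,\ell,\qquad\psi_*(h_2\cdot R)=-\Gamma.$$
Moreover $3h\cdot\psi_*R$ is the restriction of a cycle of $\mathbb{P}^5$, so it vanishes in this quotient. Hence $2d\,\ell+2\Gamma+\theta(\ell)\in\mathbb{Q}h^3$. Comparing degrees, we find for general lines $\ell,\,\ell'$
$$2d(\ell-\ell')=\theta(\ell')-\theta(\ell)\ \ {\rm in}\ CH_1(X).$$

The cycles $\theta(\ell)$ vary algebraically with $\ell$. As $Y\rightarrow\Sigma$ is surjective, they lift, over a dense open subset of $F$, to a correspondence from $F$ to $Y$ with rational coefficients. Since $q(F)=0$, we conclude that every difference of lines lies in the image of $CH_0(Y)_{alb}$. By Lemma \ref{model}, the product of any $p_g(Y)+2$ elements of $CH_1(X)$ vanishes.

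For each $N$, the tuples $(X,\ell_1,\ldots,\ell_N)$ with $X$ smooth form an irreducible variety, in which the locus $\ell_1\wedge\ldots\wedge\ell_N=0$ is a countable union of closed subsets. If these subsets were proper for every $N$, a very general $X$ would contradict what we have just proved. So for some $N=N_1$ the locus is the whole variety.
\cqfd

\section{Proof of Proposition \ref{key}\label{secproof}}
We first describe the Legendre curves by matrices. Let $z$ be a variable, and put
$$\Pi=\begin{pmatrix}0&z\\1&0\end{pmatrix},\qquad\Pi^2=z\,Id.$$
Let $V_N$ be the space of matrices $M=\sum_{j=0}^ND_j\Pi^j$, where the $D_j$ are constant diagonal matrices whose sum is scalar. It has dimension $2N+1$. The condition on the sum means that ${}^t(1,1)$ is an eigenvector of $M(1)$. Since $\Pi$ normalizes the diagonal matrices, $V_N\cdot V_{N'}\subset V_{N+N'}$. The adjugate $M^*={\rm tr}(M)Id-M$ preserves $V_N$ and reverses products.

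\begin{lemm}\label{flat}
The determinant maps $V_N$ to the space $\mathbb{C}[z]_{\leq N}$ of polynomials of degree $\leq N$, with fibers of dimension at most $N$.
\end{lemm}
{\bf Proof.} Write $\sum_jD_jw^j={\rm diag}(A(w),B(w))$, so that $A(1)=B(1)$. Then $\det M(w^2)$ is the even part of $A(w)B(-w)$, which gives the first assertion. By homogeneity and semicontinuity, it suffices to bound the fiber over $0$.

In that fiber, $A(w)B(-w)$ belongs to the $N$-dimensional space of odd polynomials of degree $\leq2N$. The pairs $(A,B)$ with a given nonzero product form finitely many orbits $\{(\tau A,\tau^{-1}B)\}$. The condition $A(1)=B(1)$ leaves finitely many points in each orbit, unless $A(1)=B(1)=0$. In that case the product lies in the hyperplane of odd polynomials vanishing at $1$. Both cases contribute dimension $\leq N$. Finally, the loci $A=0$ and $B=0$ in $V_N$ have dimension $N$.
\cqfd

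For $\lambda\in\mathbb{C}\setminus\{0,1\}$, let $E_\lambda=\{G\in V_1,\ \det G=\lambda-z\}$. Its elements are the matrices
$$G=\begin{pmatrix}a&cz\\d&b\end{pmatrix},\qquad ab=\lambda,\quad cd=1,\quad a+c=b+d.$$
With $x=-a/c$, the last equation reads $c^2x(1-x)=x-\lambda$. Setting $\eta=cx(1-x)$, we identify $E_\lambda$ with the complement of the $2$-torsion in the elliptic curve
$$\overline{E}_\lambda:\ \eta^2=x(1-x)(x-\lambda).$$
Under this identification $\iota(G)=-G$. The kernel of $G(\lambda)$ is spanned by ${}^t(\lambda,x)$, so it determines $G$ up to sign.

Put $s=a+b$, $u=c+d$ and $\omega=-dx/2\eta$. Differentiating $a+c=b+d$ gives $s\,\dlog a+u\,\dlog c=0$. We also have $\dlog a-\dlog c=\dlog x=-(s+u)\omega$. Hence
\begin{equation}\label{dlog}
\dlog a=-u\,\omega,\qquad\dlog c=s\,\omega.
\end{equation}
The involution $G\mapsto G^*$ fixes $s$ and sends $c$ to $-c$, so it preserves $\omega$. It is therefore a translation by a $2$-torsion point, and
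\begin{equation}\label{adj}
\delta(G^*)=\delta(G)\ \ {\rm in}\ CH_0(\overline{E}_\lambda).
\end{equation}

Let $H\subset\{\pm1\}^N$ be the subgroup of elements whose coordinates have product $1$.

\begin{lemm}\label{inj}
Let $\lambda_1,\ldots,\lambda_N\in\mathbb{C}\setminus\{0,1\}$ be distinct. The product map
$$(E_{\lambda_1}\times\ldots\times E_{\lambda_N})/H\rightarrow V_N,\qquad(G_1,\ldots,G_N)\mapsto G_1\cdots G_N,$$
is injective, and $\det:V_N\rightarrow\mathbb{C}[z]_{\leq N}$ is smooth at every nonzero multiple of a point of its image.
\end{lemm}
{\bf Proof.} At $z=\lambda_N$, the first $N-1$ factors are invertible, so the product has the same kernel as $G_N$. This determines $G_N$ up to sign, and injectivity follows by induction. For the second assertion, let each $G_i$ vary holomorphically with $\lambda_i$. The map
$$(\tau,\lambda_1,\ldots,\lambda_N)\mapsto\det(\tau G_1\cdots G_N)=\tau^2\prod_i(\lambda_i-z)$$
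is a local isomorphism for $\tau\neq0$.
\cqfd

The next lemma is the main point. It relies on Voisin's theorem \cite{voisininv} that a symplectic involution of a complex projective $K3$ surface induces the identity on $CH_0$.

\begin{lemm}\label{swap}
Let $\lambda_1\neq\lambda_2$ belong to $\mathbb{C}\setminus\{0,1\}$. The equation
$$G_1G_2=G'_2G'_1,\qquad G_i,\,G'_i\in E_{\lambda_i},$$
defines a birational self-map $(G_1,G_2)\mapsto(G'_1,G'_2)$ of $(E_{\lambda_1}\times E_{\lambda_2})/\pm1$. Whenever it is satisfied,
$$\delta(G'_1)\times\delta(G'_2)=-\delta(G_1)\times\delta(G_2)\ \ {\rm in}\ CH_0(\overline{E}_{\lambda_1}\times\overline{E}_{\lambda_2}).$$
\end{lemm}
{\bf Proof.} Put $q=(\lambda_1-z)(\lambda_2-z)$ and $Z_q=\{M\in V_2,\ \det M=q\}$. As coordinates on $V_2$ we use $p,\,p',\,r,\,r',\,\kappa$, where
$$D_0={\rm diag}(p,p'),\qquad D_2={\rm diag}(r,r'),\qquad D_0+D_1+D_2=\kappa\,Id.$$
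The eigenvalues of $M(1)$ are $\kappa$ and $\kappa'=p+p'+r+r'-\kappa$. Comparing $\det M$ and $q$ at $z=0,\,\infty,\,1$, we see that $Z_q$ is defined by $pp'=q(0)$, $rr'=1$ and $\kappa\kappa'=q(1)$. It is thus the hypersurface
$$p+\frac{q(0)}{p}+r+\frac{1}{r}=\kappa+\frac{q(1)}{\kappa}$$
in $(\mathbb{C}^*)^3$. It has finitely many singular points, so it is normal. It is irreducible: otherwise the equation would have a root $\kappa$ which is a unit of $\mathbb{C}[p^{\pm1},r^{\pm1}]$, hence a monomial, whereas the left hand side has four terms.

By Lemma \ref{inj} and Zariski's main theorem, multiplication in either order is an open immersion of $(E_{\lambda_1}\times E_{\lambda_2})/\pm1$ into $Z_q$. This proves the first assertion. We use the order $G_1G_2$ to identify an open subset of $Z_q$ with an open subset of the Kummer surface $K$ of $\overline{E}_{\lambda_1}\times\overline{E}_{\lambda_2}$.

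For $M=G_1G_2$, we have $p=a_1a_2$ and $r=c_1/c_2$. The matrix $G_i(1)$ has eigenvalue $(s_i+u_i)/2$ on ${}^t(1,1)$, and its other eigenvalue is $(s_i-u_i)/2$. Together with (\ref{dlog}), this gives
$$\kappa-\kappa'=\frac{s_1u_2+s_2u_1}{2},\qquad\dlog p\wedge\dlog r=(s_1u_2+s_2u_1)\,\omega_1\wedge\omega_2.$$
So $(\kappa-\kappa')^{-1}\dlog p\wedge\dlog r$ generates $H^{2,0}(K)$. The involution $j(M)=-M^*$ of $Z_q$ sends $(p,r,\kappa)$ to $(-p',-r',-\kappa')$, and preserves this form. It extends to a symplectic involution of $K$, which acts trivially on $CH_0(K)$ by Voisin's theorem.

The assignment $G_1G_2\mapsto\delta(G_1)\times\delta(G_2)$ is induced by a correspondence from $K$, namely the pull-back to the abelian surface followed by $Id-(Id\times\iota)_*$. It is therefore invariant under $j$. If $G_1G_2=G'_2G'_1$, then $j(G_1G_2)=(-{G'_1}^*)\,{G'_2}^*$, and (\ref{adj}) yields
$$\delta(G_1)\times\delta(G_2)=\delta(-{G'_1}^*)\times\delta({G'_2}^*)=-\delta(G'_1)\times\delta(G'_2).$$
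\cqfd

{\bf Proof of Proposition \ref{key}.} The map
$$\Phi:Y^N\rightarrow CH_0(Y^N),\qquad(y_1,\ldots,y_N)\mapsto\delta(y_1)\wedge\ldots\wedge\delta(y_N),$$
is induced by a correspondence. Denote by $t_i\in C$ the image of $y_i$. Let $U\subset Y^N$ be the dense open subset where the $\lambda(t_i)$ are distinct and different from $0,\,1,\,\infty$, and where no $y_i$ is a $2$-torsion point. On $U$, we view $y_i$ as a matrix $G_i\in E_{\lambda(t_i)}$. It is enough to prove that $\Phi$ vanishes on $U$.

The map $U\rightarrow C^{(N)}$, $y\mapsto\sum_it_i$, is smooth of relative dimension $N$. Let $L$ be a line bundle of degree $N$ on $C$, put $P=|L|$, and let $T$ be an irreducible component of the inverse image of $P$ in $U$. Such components cover $U$, so it suffices to show that $\Phi$ vanishes on $T$. By Riemann--Roch,
$$h:=h^0(L)\geq N-g+1>e.$$
The variety $T$ dominates $P$, has dimension $N+h-1$, and is a union of fibers of $U\rightarrow C^N$.

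The norm along $\lambda$ is a homogeneous polynomial map of degree $2e$,
$${\rm Nm}:H^0(C,L)\rightarrow H^0(\mathbb{P}^1,\mathcal{O}(N))=\mathbb{C}[z]_{\leq N}.$$
Write $D=\sum_tm_t\,t$. The coefficient of $z^N$ in ${\rm Nm}(\xi)$ is the norm of the restriction of $\xi$ to $2D$, hence a constant multiple of $\prod_t\xi(t)^{2m_t}$. So there is a form $\phi$ of degree $e$ on $H^0(C,L)$ such that
$${\rm Nm}(\xi)=\phi(\xi)^2\prod_i(\lambda(t_i)-z)$$
whenever ${\rm div}\,\xi=\sum_it_i$ is disjoint from $D$.

Let $\varpi:\mathbb{V}\rightarrow P$ be the total space of $V_N\otimes\mathcal{O}_P(e)$. Its points are the pairs $(\xi,M)$ with $\xi\neq0$, modulo $(\xi,M)\sim(\tau\xi,\tau^eM)$. Let $\mathcal{Z}\subset\mathbb{V}$ be the subscheme defined by $\det M={\rm Nm}(\xi)$. We have a morphism over $P$
$$\nu:T\rightarrow\mathcal{Z},\qquad y\mapsto(\xi,\ \phi(\xi)\,G_1\cdots G_N),\qquad{\rm div}\,\xi=\sum_it_i.$$
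Its fibers are finite by Lemma \ref{inj}. Let $Z\subset\mathcal{Z}$ be the closure of its image.

\begin{claim}
(i) $\Phi$ is constant on a general fiber of $\nu$.

(ii) $Z$ is uniruled, and no component of the general fiber of $Z\rightarrow P$ is uniruled.
\end{claim}

Let us assume this and conclude. Choose smooth projective models $\widetilde{T}$ and $\widetilde{Z}$ for which the maps $\widetilde{T}\rightarrow Y^N$ and $\widetilde{T}\stackrel{\nu}{\rightarrow}\widetilde{Z}\rightarrow P$ are morphisms. Let $y\in\widetilde{T}$ be very general, so that $\nu$ is finite \'etale, say of degree $m$, over a neighborhood of $\nu(y)$. By (ii), there is a map $\mathbb{P}^1\rightarrow\widetilde{Z}$ which sends $0$ to $\nu(y)$ and whose composition with $\widetilde{Z}\rightarrow P$ is nonconstant.

Let $R$ be the normalization of the union of the components of $\widetilde{T}\times_{\widetilde{Z}}\mathbb{P}^1$ which dominate $\mathbb{P}^1$. It is a curve, finite of degree $m$ over $\mathbb{P}^1$, and its fibers $R_v$ are rationally equivalent $0$-cycles. By (i), for every $v\in\mathbb{P}^1$,
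$$\Phi(R_v)=\Phi(R_0)=m\,\Phi(y).$$

Choose $t_0\in C$ with $\lambda(t_0)=0$. The fiber $Y_{t_0}$ is a connected union of rational curves, so $\delta$ vanishes on it. Our rational curve meets the locus $\{\xi(t_0)=0\}\subset P$ at some parameter $v$. Every point of $R_v$ then maps to an $N$-tuple with one coordinate in $Y_{t_0}$, and so $\Phi(R_v)=0$. Hence $\Phi(y)=0$. As very general points generate $CH_0(\widetilde{T})$, the map $\Phi$ vanishes on $\widetilde{T}$, and thus on $T$.

\vspace{0.3cm}

{\bf Proof of the claim.} (i) Replacing two adjacent factors $(G_i,G_{i+1})$ by $(G'_{i+1},G'_i)$, as in Lemma \ref{swap}, changes neither the divisor $\sum_it_i$ nor the product of the matrices. It does not change $\Phi$ either, since
$$\delta(G'_{i+1})\wedge\delta(G'_i)=-\delta(G'_i)\wedge\delta(G'_{i+1})=\delta(G_i)\wedge\delta(G_{i+1}).$$
Write each permutation as a product of adjacent transpositions. The points of $U$ at which all the corresponding sequences of replacements can be carried out form a constructible set. This set is dense in every fiber of $U\rightarrow C^N$, because each replacement is birational modulo $H$. It therefore contains a general point $y$ of $T$.

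Suppose that $\nu(y')=\nu(y)$. Then $y'$ lies over a permutation of $(t_1,\ldots,t_N)$ and has the same matrix product as $y$. By Lemma \ref{inj}, it agrees up to $H$ with the point obtained from $y$ by the replacements attached to this permutation. Since $\Phi$ is $H$-invariant, $\Phi(y')=\Phi(y)$.

(ii) The scheme $\mathcal{Z}$ is cut out in $\mathbb{V}$ by $N+1$ sections of $\varpi^*\mathcal{O}_P(2e)$. By Lemma \ref{flat}, it is a local complete intersection of pure dimension $N+h-1$. Adjunction gives
$$\omega_{\mathcal{Z}}=\varpi^*\mathcal{O}_P\bigl(-h-(2N+1)e+2e(N+1)\bigr)=\varpi^*\mathcal{O}_P(e-h).$$
For dimension reasons $Z$ is a component of $\mathcal{Z}$, and $\mathcal{Z}$ is generically smooth along $Z$ by Lemma \ref{inj}. On the smooth locus of the normalization of $Z$, the canonical class is therefore $\varpi^*\mathcal{O}_P(e-h)$ minus an effective divisor, the conductor.

Now $\mathbb{V}$ is the open subset $\xi\neq0$ of a weighted projective space. The boundary of $Z$ in this space lies in the projectivization of $\{\xi=0,\ \det M=0\}$, which has dimension $\leq N-1$ by Lemma \ref{flat}. So the boundary has codimension $\geq h\geq2$ in the closure $\overline{Z}$.

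Consider general complete intersection curves of very ample divisors in the normalization of $\overline{Z}$. They pass through the general point, avoid the boundary and the singular locus, and are not contained in the conductor. They are not contracted by $\varpi$, whose fibers are affine. Since $e-h<0$, the canonical class has negative degree on them. By the theorem of Miyaoka and Mori \cite{mimo}, a smooth projective variety is uniruled if a curve of negative canonical degree passes through its general point. Applying this to a resolution of $\overline{Z}$, we find that $Z$ is uniruled.

Finally, by Lemma \ref{inj}, each component of the general fiber of $Z\rightarrow P$ is birational to a quotient $(\overline{E}_{\lambda_1}\times\ldots\times\overline{E}_{\lambda_N})/H$. The form $\omega_1\wedge\ldots\wedge\omega_N$ is $H$-invariant, so a smooth projective model of this quotient has a nonzero canonical form and is not uniruled. This proves the claim, and with it Proposition \ref{key}.
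\cqfd

\end{document}
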